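\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\divergence}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Conjecture}{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Optimality of rolls]{Optimality of rolls for the
Swift--Hohenberg energy away from onset}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that straight periodic rolls have the least energy per unit
volume for the Swift--Hohenberg equation
$\partial_t u=-(1+\Delta)^2u+\eps u-u^3$, in every dimension and for
every $0<\eps\leq1$. These are all the positive values of~$\eps$ for
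which zero is the only constant equilibrium. Up to rigid motions, the
optimal roll is the only periodic function attaining the minimum.
The same lower bound holds on convex domains with Neumann conditions
and on compact manifolds with non-negative Ricci curvature.

The proof rests on a general principle that extends certain calibrations
of one-dimensional second-order variational problems to all dimensions.

\bigskip
\noindent\textbf{Keywords:} Swift--Hohenberg energy, stripe formation,
global minimisers, calibrations, Bochner's formula

\noindent\textbf{MSC (2020):} 35B36, 49K10, 35J35
\end{abstract}

\maketitle

\section{Introduction}

The equation introduced by Swift and Hohenberg~\cite{SH} in 1977
to describe thermal convection has become a standard model of pattern
formation~\cite{CH}. Up to a factor of two, it is the gradient flow of
\begin{equation}\label{energy}
  \E_\eps^\Omega[u]:=\int_\Omega
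  \Big[(\Delta u+u)^2-\eps u^2+\tfrac12u^4\Big],
\end{equation}
which is also the free energy in Brazovskii's theory of weak
crystallisation~\cite{Br}. The first term selects a wavelength but no
direction, so that squares, hexagons and quasi-periodic patterns all
compete with the one-dimensional periodic patterns called \emph{rolls}.
It has long been expected that rolls have the lowest energy.

On the line, the existence and the structure of periodic minimisers
were studied in~\cite{LM,CMM,MPT}. In the plane, the linear stability
of rolls for small~$\eps$ was analysed by Mielke~\cite{Mi}, and
computer-assisted methods for the stability of individual patterns
have been developed by van den Berg and Blanco~\cite{BB}.
These planar results do not compare rolls with arbitrary competitors.

Global minimality of stripes has been proved for other models,
among them long-range Ising systems~\cite{GS} and isotropic non-local
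isoperimetric problems close to a critical coupling~\cite{DR}.
The closest work to ours is very recent: Reggiani~\cite{Reg}
proved the optimality of lamellae for the sharp-interface
Ohta--Kawasaki and Yukawa energies in dimensions two to seven,
and a proof by calibration was then given in~\cite{Cal}.
In those problems the competitors take only two values
and the optimal profile is explicit.
Neither is true of~\eqref{energy}.

In this paper we determine the ground states of~\eqref{energy} from the
onset $\eps=0$ up to the value $\eps=1$, beyond which the constant
equilibria $\pm\sqrt{\eps-1}$ appear.

\begin{Theorem}\label{Thm.torus}
Let $0<\eps\leq1$. There is a non-constant periodic function
$U:\Real\to\Real$, with mean energy
$e_\eps\in[-0.336\,\eps^2,-\eps^2/3]$, such that for every $d\geq1$,
every $d$-dimensional flat torus~$\Omega$ and every
$u\in W^{2,2}(\Omega)\cap L^4(\Omega)$,
\begin{equation}\label{main}
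  \E_\eps^\Omega[u]\geq e_\eps\,|\Omega| \,.
\end{equation}
Equality holds if, and only if, the lift of~$u$ to~$\Real^d$ is
$U(n\cdot x+x_0)$ for some unit vector~$n$ and some $x_0\in\Real$.
\end{Theorem}
\noindent
Thus these rolls are the only global minimisers on every torus,
however large, into which they fit.
Periodicity is not needed for the lower bound: cutting a function off
in a layer of unit width and placing it in a large torus,
we obtain the following.

\begin{Corollary}
Let $0<\eps\leq1$. If $u\in C^2(\Real^d)$ is bounded together with its
first and second derivatives, and $B_R$ is the ball of radius~$R$, then
$$
  \liminf_{R\to\infty}\,\frac{\E_\eps^{B_R}[u]}{|B_R|}\geq e_\eps \,.
$$
\end{Corollary}

The inequality also persists in the presence of curvature.

\begin{Theorem}\label{Thm.curved}
Let $0<\eps\leq1$. Let $\Omega$ be a smooth compact Riemannian manifold
with non-negative Ricci curvature whose boundary is empty or convex.
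Then~\eqref{main} holds for every $u\in C^3(\Omega)$ with
$\partial u/\partial\nu=0$ on~$\partial\Omega$.
\end{Theorem}
\noindent
In particular, this applies to smooth bounded convex domains
in~$\Real^d$.

Both theorems are proved by adding a divergence to the energy density
and completing squares. This is a classical source of lower bounds:
see \cite[Sec.~2.4]{AFK} for Robin eigenvalues,
\cite{LM}~for second-order problems on the line, and~\cite{JK} for the
Aviles--Giga energy. Our first divergence calibrates the roll.
For $d\geq2$ it leaves a term that is linear in the mean curvature of
the level sets of~$u$. We remove this term by a second divergence,
a weighted form of the Bochner--Reilly identity~\cite{Rei};
an indefinite term is also removed by a divergence in~\cite{Cal}.
The main observation is that the weight can be found from a transport
equation, and that a convexity property of the one-dimensional
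calibration then makes every remaining term non-negative.

This principle is established in Section~\ref{Sec.principle}.
The roll is studied in Section~\ref{Sec.roll}, and the theorems are
proved in Section~\ref{Sec.proofs}. We do not settle the range $\eps>1$,
which is discussed at the end of the paper.

\section{From one dimension to all dimensions}\label{Sec.principle}

Throughout this section, $\Omega$ and~$u$ are as in
Theorem~\ref{Thm.curved}. On the open set
$\Omega':=\{\nabla u\neq0\}$ we put $n:=\nabla u/|\nabla u|$
and split the Hessian along $\Real n\oplus n^\perp$:
$$
  \nabla^2u=\begin{pmatrix} r&\mu^T\\ \mu&P\end{pmatrix},
  \qquad h:=\operatorname{tr}P \,,\qquad \Delta u=r+h \,.
$$

\subsection{Admissible functions}
The variables $t\in\Real$, $p\geq0$ and $Y=p^2$ will stand for the
values of $u$, $|\nabla u|$ and $|\nabla u|^2$, and subscripts in these
variables denote partial derivatives. We call $\Theta(t,p)$
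\emph{admissible} if:
\begin{enumerate}
\item[(i)] $\Theta$ is locally Lipschitz, odd in~$t$ and of class~$C^1$
away from finitely many values of~$t$, and $\Theta_p$ is continuous;
\item[(ii)] $\Theta=\alpha(t)+\frac13\sigma(t)p^2$ for small~$p$,
locally uniformly in~$t$, where $\alpha>0$ on $(0,\infty)$ and
$\int_0^\infty\alpha=\infty$;
\item[(iii)] for $t\geq0$, $\Theta$ is convex in~$p$ and
$0\leq p\,\Theta_p\leq2\Theta$.
\end{enumerate}
We write
$$
  \beta:=p\,\Theta_p \,,\qquad \Psi:=\Theta+\beta \,.
$$

\begin{Lemma}\label{Lem.weight}
Let $\Theta$ be admissible, with $\Theta_Y$ and $\Theta_{YY}$
continuous. There is $C(t,Y)$ of class~$C^1$ on $\Real\times(0,\infty)$
such that $b:=C_Y$ and $c:=C/Y$ satisfy
\begin{equation}\label{transport}
  C_t-\Psi\,C_Y=-\beta \,,\qquad
  0\leq b\leq1 \,,\qquad 0\leq c\leq 2b-b^2 \,.
\end{equation}
\end{Lemma}
\begin{proof}
For $t\geq0$, let $Y(\cdot)$ be the solution of $Y'=-\Psi$ through the
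point $(t,Y)$. Since $\Psi\geq\alpha$, it reaches zero transversally at
some finite $t_1>t$. Define
\begin{equation}\label{C}
  C(t,Y):=\int_t^{t_1}\beta\,\der s\geq0 \,,
\end{equation}
the integrand being evaluated along this curve. Then $C$ is~$C^1$ and
solves the equation in~\eqref{transport}. As $\Psi=\beta=0$ at $t=0$,
we have $C_t=0$ there, so the even extension in~$t$ is a $C^1$
solution for all~$t$.

Because $\beta$ vanishes at $Y=0$, differentiation of~\eqref{C} gives
$b=\int_t^{t_1}\beta_Y\exp(-\int_t^s\Psi_Y)\,\der s$.
Let a dot denote $-\der/\der t$ along the curve.
Then $Y=C=b=0$ at~$t_1$, and
$$
  \dot Y=\Theta+\beta \,,\qquad \dot C=\beta \,,\qquad
  \dot b=\beta_Y(1-b)-\Theta_Y\,b \,.
$$
By~(iii), $2Y\Theta_Y=\beta\geq0$ and
$2Y\beta_Y=\beta+p^2\Theta_{pp}\geq\beta$.
Hence $b$ stays in $[0,1]$ and $2Y\dot b\geq\beta(1-2b)$.
The quantity $Q:=Y(2b-b^2)-C$ vanishes at~$t_1$ and satisfies
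\begin{align*}
  \dot Q&\geq(\Theta+\beta)\,b(2-b)+\beta(1-b)(1-2b)-\beta\\
  &=b\,\big[\Theta(2-b)-\beta(1-b)\big]\geq\Theta\,b^2\geq0 \,,
\end{align*}
where we used $\beta\leq2\Theta$. Therefore $Q\geq0$.
\end{proof}

\subsection{A weighted Bochner inequality}
We shall use the following remark twice. Suppose that a vector
field~$X$ is locally Lipschitz on~$\Omega'$, has bounded divergence
and satisfies $|X|\leq\mathrm{const}\,|\nabla u|$. Then
\begin{equation}\label{Gauss}
  \int_{\Omega'}\divergence X=\int_{\Omega'\cap\partial\Omega}X\cdot\nu \,.
\end{equation}
Indeed, multiply~$X$ by a cut-off function of $|\nabla u|/\delta$.
The error is at most a constant times the measure of
$\{\delta<|\nabla u|<2\delta\}$, which tends to zero with~$\delta$.

\begin{Proposition}\label{Prop.Bochner}
For every admissible~$\Theta$,
$$
  \mathcal{R}[u]:=\int_{\Omega'}
  \Big[\big(\Delta u+\tfrac12\Psi\big)^2-\beta h\Big]\geq0 \,.
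$$
\end{Proposition}
\begin{proof}
Assume first that Lemma~\ref{Lem.weight} applies, and consider
$$
  Z:=c(u,|\nabla u|^2)\,\big(\Delta u\,\nabla u-\nabla^2u\,\nabla u\big) \,.
$$
By Bochner's formula, the divergence of the last bracket equals
$$
  (\Delta u)^2-|\nabla^2u|^2-\Ric(\nabla u,\nabla u)
  =2(rh-|\mu|^2)+h^2-|P|^2-\Ric(\nabla u,\nabla u) \,.
$$
The derivatives of~$c$ contribute $c_tYh+2Yc_Y(rh-|\mu|^2)$. Thus
$$
  \divergence Z=2b\,(rh-|\mu|^2)+C_t\,h
  +c\,\big(h^2-|P|^2-\Ric(\nabla u,\nabla u)\big) \,.
$$
Put $D:=\Delta u+\frac12\Psi$. Substituting $r=D-\frac12\Psi-h$ and
$C_t=b\Psi-\beta$, we arrive at
\begin{multline*}
  D^2-\beta h=\divergence Z+(D-bh)^2+(2b-b^2-c)\,h^2\\
  +2b\,|\mu|^2+c\,|P|^2+c\Ric(\nabla u,\nabla u) \,.
\end{multline*}
All the terms after $\divergence Z$ are non-negative. On the boundary,
differentiating the Neumann condition along~$\nabla u$ gives
$Z\cdot\nu=c\,\mathrm{II}(\nabla u,\nabla u)\geq0$, where
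$\mathrm{II}$ is the second fundamental form. By~\eqref{Gauss},
\begin{equation}\label{remainder}
  \mathcal{R}[u]\geq\int_{\Omega'}c\,|P|^2\geq0 \,.
\end{equation}

In general, let $\varrho_\delta$ be a smooth probability density
supported in $(1-\delta,1+\delta)$ with
$\int s^2\varrho_\delta(s)\,\der s=1$, and set
\begin{equation}\label{mollify}
  \Theta^\delta(t,p):=\int\Theta(t,sp)\,\varrho_\delta(s)\,\der s \,.
\end{equation}
This function satisfies the hypotheses of Lemma~\ref{Lem.weight}.
As $\delta\to0$, $\Theta^\delta$ and $p\,\Theta^\delta_p$ converge
locally uniformly to $\Theta$ and~$\beta$, and the claim follows.
\end{proof}

\subsection{The comparison principle}
\begin{Theorem}\label{Thm.principle}
Let $\Phi:\Real\to[0,\infty)$ be continuous.
Suppose that there is an admissible~$\Theta$ such that
\begin{equation}\label{HJ}
  H(t,p):=\Phi+(\Theta_t-2)\,p^2-\tfrac14\Psi^2\geq0
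\end{equation}
for all $p\geq0$ and all but finitely many~$t$. Then
\begin{equation}\label{identity}
  \int_\Omega\big[(\Delta u)^2-2|\nabla u|^2+\Phi(u)\big]
  =\int_{\Omega\setminus\Omega'}\Phi(u)
  +\int_{\Omega'}H(u,|\nabla u|)+\mathcal{R}[u] \,,
\end{equation}
and each of the three terms on the right is non-negative.
\end{Theorem}
\begin{proof}
Almost everywhere on~$\Omega'$,
$\divergence(\Theta\nabla u)=\Psi\Delta u+\Theta_t|\nabla u|^2-\beta h$.
By~\eqref{Gauss}, this integrates to zero. Adding it to the integrand,
and recalling that $\nabla^2u=0$ almost everywhere on
$\Omega\setminus\Omega'$, we obtain~\eqref{identity}.
The last term is non-negative by Proposition~\ref{Prop.Bochner}.
\end{proof}

Condition~\eqref{HJ} is the Hamilton--Jacobi inequality of the
one-dimensional problem. It remains to solve it in the admissible
class, with equality along a roll.

\section{The optimal roll}\label{Sec.roll}

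From now on $0<\eps\leq1$, and $\langle\cdot\rangle$ denotes the mean
over a period.

\subsection{Existence and bounds}
\begin{Lemma}\label{Lem.roll}
There are $k>0$ and an analytic solution
$U(x)=\sum_{j\ \mathrm{odd}}a_j\sin(jkx)$ of
$(1+\partial_x^2)^2U=\eps U-U^3$ such that
$\langle U''^2\rangle=\langle U'^2\rangle$ and $U'>0$ for
$|x|<\pi/(2k)$. Its mean energy $-\ell$ and its amplitude $A:=\max U$
satisfy
\begin{equation}\label{roll.bounds}
  \tfrac13\eps^2\leq\ell\leq0.336\,\eps^2 \,,\quad
  A^2\leq1.35\,\eps \,,\quad U'^2<1.4\,\eps \,,\quad
  -\frac15\leq1+\frac{U'''}{U'}\leq\frac12 \,.
\end{equation}
\end{Lemma}
\begin{proof}
We minimise
$$
  J(V,q):=\big\langle(V+qV'')^2-\eps V^2+\tfrac12V^4\big\rangle
$$
over $q\in[\frac89,1]$ and over
$V(\theta)=\sum_{j\ \mathrm{odd}}a_j\sin j\theta$ in~$W^{2,2}$.
A minimiser exists by the direct method, and we may assume that
$a:=a_1\geq0$. Put $k:=\sqrt q$, $U(x):=V(kx)$ and $\ell:=-J(V,q)$.
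The trial function $\sqrt{4\eps/3}\,\sin\theta$ with $q=1$ gives
$\ell\geq\eps^2/3$. Since $V^3$ has the symmetries of~$V$, the
Euler--Lagrange equation is the full differential equation.
In terms of sine coefficients it reads
\begin{equation}\label{EL}
  \big[(qj^2-1)^2-\eps\big]\,a_j=-(V^3)_j \,.
\end{equation}

\emph{Rough bounds.}
Testing with~$V$ gives $\ell=\frac12\langle V^4\rangle$ and
$$
  0\leq\langle(V+qV'')^2\rangle
  =\eps\langle V^2\rangle-\langle V^4\rangle
  \leq\eps\langle V^2\rangle-\langle V^2\rangle^2\leq\tfrac14\eps^2 \,.
$$
In particular, $\frac23\eps\leq\langle V^2\rangle\leq\eps$.
For $j\geq3$ we have $qj^2-1\geq\frac79j^2$, and the sum of $j^{-4}$
over odd $j\geq3$ is less than $0.0147$. The Schwarz inequality yields
$\sum_{j\geq3}|a_j|\leq0.111\,\eps$. Consequently,
$$
  1.32\,\eps\leq a^2\leq2\eps \,,\qquad
  \tau:=\frac1a\sum_{j\geq3}|a_j|<0.1 \,.
$$
The sum of the moduli of the Fourier coefficients is a
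submultiplicative norm~$\|\cdot\|$, so that
\begin{equation}\label{cube}
  V^3=\tfrac14a^3(3\sin\theta-\sin3\theta)+W \,,\qquad
  \|W\|\leq\big[(1+\tau)^3-1\big]\,a^3 \,.
\end{equation}
Summing~\eqref{EL} over $j\geq3$ gives
$48\tau\leq2(\frac14+3.31\tau)$, whence $\tau\leq0.0121$.
Therefore $\|W\|\leq3.04\,\tau a^3\leq0.037a^3$, and $a_3>0$
by~\eqref{EL}.

\emph{The wavenumber.}
We have $\partial_qJ=-(1-q)a^2+\sum_{j\geq3}j^2(qj^2-1)a_j^2$.
By~\eqref{EL} and~\eqref{cube}, the last sum is positive and at most
$\frac97\cdot\frac{49}{48}\cdot0.287a^3\cdot\tau a<0.01a^2$.
Thus $q$ is not an endpoint of $[\frac89,1]$, and $\partial_qJ=0$.
This gives $0.99<q<1$ and $\langle U''^2\rangle=\langle U'^2\rangle$.

\emph{Refined bounds.}
The part of $(V^3)_1$ that is linear in the higher modes is
$-\frac34a^2a_3$. Hence~\eqref{EL} with $j=1$ implies
$\eps\geq\frac34a^2(1-\tau-4.1\tau^2)$, so that $a^2\leq1.351\,\eps$.
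As $q>0.99$, we now have $61.5\,\tau\leq1.351(\frac14+3.04\tau)$.
Using the equation for $j=1$ once more, we get
$$
  \tau\leq0.0059 \,,\qquad a^2\leq1.342\,\eps \,.
$$
Only~$W$ contributes to the modes $j\geq5$, and so
$$
  \sum_{j\geq5}j^2(qj^2-1)|a_j|\leq1.06\,\|W\|\leq0.026\,a \,,\qquad
  \sum_{j\geq5}j^2|a_j|\leq0.0011\,a \,.
$$
Since $|\cos j\theta/\cos\theta|\leq j$ for odd~$j$ and
$-3\leq\cos3\theta/\cos\theta\leq1$, it follows that
\begin{gather*}
  \frac{V'}{a\cos\theta}\geq1-9\tau-0.0011>0.945 \,,\\
  -24\tau-0.026\leq\frac{(V+qV'')'}{a\cos\theta}\leq72\tau+0.036 \,.
\end{gather*}
This proves the monotonicity and the last bound
in~\eqref{roll.bounds}. The other bounds follow from
$\ell\leq\frac12\eps\langle V^2\rangle\leq\frac14\eps a^2(1+\tau^2)$,
from $A=a-a_3+a_5-\dots$, and from $|U'|\leq\sum j|a_j|\leq1.018\,a$.
\end{proof}

We define $e_\eps:=-\ell$ and
\begin{equation}\label{Phi}
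  \Phi(t):=\tfrac12t^4+mt^2+\ell \,,\qquad m:=1-\eps\geq0 \,.
\end{equation}
With this choice the left-hand side of~\eqref{identity} is
$\E_\eps^\Omega[u]-e_\eps|\Omega|$.

\subsection{A differential inequality for the potential}
For $t\geq0$, let
$$
  \varphi:=\sqrt\Phi \,,\qquad M:=\frac{2(\varphi'-1)}{\varphi} \,.
$$
The function~$\varphi$ is convex, since
\begin{equation}\label{convex}
  \varphi''=\frac{t^6+3mt^4+6\ell t^2+2m\ell}{2\varphi^3}
  \geq\frac{t^2}{\varphi}=\frac{t\,\varphi'}{t^2+m} \,.
\end{equation}
In the variable $\xi:=t^2/\eps$ we have
\begin{equation}\label{scaled}
  \varphi=t\sqrt{1+\eps\gamma} \,,\qquad
  \varphi'=\frac{1+\eps(\xi-1)}{\sqrt{1+\eps\gamma}} \,,\qquad
  \gamma:=\frac\xi2-1+\frac{\ell}{\eps^2\xi} \,.
\end{equation}

\begin{Lemma}\label{Lem.Riccati}
If $0<t\leq\sqrt{5\eps/3}$ and $\varphi'(t)\geq1$, then
$M'(t)>\frac34M(t)^2$.
\end{Lemma}
\begin{proof}
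Write $\varphi'=1+\eps v$ with $v\geq0$. Then
$$
  \Phi\,\big(M'-\tfrac34M^2\big)=\Phi''-3+8\varphi'-7\varphi'^2
  =\eps\,(6\xi-2-6v-7\eps v^2) \,,
$$
so it suffices to show that $6v+7v^2<6\xi-2$.
Since $\ell\geq\eps^2/3$, we have $\gamma\geq-0.184$ for all~$\xi$, and
$\gamma\geq-0.046$ for $\xi\geq1.45$. By convexity in~$\eps$,
$(1+\eps\gamma)^{-1/2}\leq1+c_0\eps$ with $c_0=0.108$ and $c_0=0.024$,
respectively.

If $\xi\leq1$, then $0\leq v\leq\xi-1+0.108$.
Thus $\xi\geq0.892$ and $v\leq0.108$, and the claim is clear.
If $\xi\geq1$, then $v\leq\bar v:=(1+c_0)\xi-1$.
The function $6\bar v+7\bar v^2-6\xi+2$ is convex in~$\xi$.
For $c_0=0.108$ it is less than $-0.4$ at $\xi=1$ and at $\xi=1.45$.
For $c_0=0.024$ it is less than $-0.2$ at $\xi=1.45$ and at
$\xi=\frac53$.
\end{proof}

\subsection{A calibration along the roll}
On a half-period where $U$ increases, define functions of
$t\in[-A,A]$ by
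$$
  U'^2=y(U) \,,\qquad U''=-R(U) \,,\qquad N:=1-R' \,.
$$
Then $y$ and~$N$ are even, $R$ is odd and $y'=-2R$.
By~\eqref{roll.bounds}, $-\frac15\leq N\leq\frac12$.
In particular, $R$ is increasing and $R(A)>0$.
As $U$ is even about its non-degenerate maximum, the three functions
are analytic up to $t=A$, where $y$ has a simple zero.

The equation for~$U$ has the first integral
$2U'U'''-U''^2+2U'^2+\Phi(U)$. Its mean vanishes, because
$\langle U''^2\rangle=\langle U'^2\rangle$ and
$\langle U''^2-2U'^2+\Phi(U)\rangle=0$. Hence
\begin{equation}\label{first.integral}
  2yN=R^2-\Phi \,,\qquad R(A)=\varphi(A) \,.
\end{equation}
We introduce
$$
  \sigma(t):=\frac{6}{y(t)^{3/2}}\int_t^A\sqrt y\,N \,,\qquad
  \alpha:=2R-\sigma y \,,\qquad
  \kappa:=\tfrac13\sigma'-\tfrac14\sigma^2 \,.
$$
The integral $\int_0^A\sqrt y\,N$ equals that of $U'^2-U''^2$ over a
quarter of a period, which is zero. Thus $\sigma$ and~$\alpha$ are
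odd, and they are analytic on $[-A,A]$.
By definition, $\frac13y\sigma'=\sigma R-2N$.
Together with~\eqref{first.integral}, this gives
\begin{equation}\label{system}
  \Phi-\tfrac14\alpha^2=\kappa y^2 \,,\qquad
  \alpha'=2+\tfrac12\alpha\sigma-2\kappa y \,.
\end{equation}

\begin{Lemma}\label{Lem.signs}
The functions $\alpha$, $\sigma$ and $\kappa$ are positive on $(0,A)$.
Moreover, $\alpha(A)=2\varphi(A)$ and $\sigma(A)=M(A)>0$.
\end{Lemma}
\begin{proof}
The function $\vartheta:=2(R-\varphi)/y$ is analytic on $[0,A]$, with
$2N=\frac12\vartheta(R+\varphi)$ and
$2\varphi-\alpha=y(\sigma-\vartheta)$.
Differentiating and using~\eqref{system}, we find
\begin{equation}\label{theta}
  y\vartheta'=\varphi\,(\vartheta-M)+\tfrac34y\vartheta^2 \,,\qquad
  \big[\sqrt y\,(2\varphi-\alpha)\big]'
  =-\sqrt y\,\varphi\,(\vartheta-M) \,.
\end{equation}
At $t=A$ we obtain $\alpha=2\varphi$ and $\sigma=2N/R=\vartheta=M$.

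We first show that
\begin{equation}\label{theta.M}
  \vartheta(t)>M(t)\qquad\text{whenever $0<t<A$ and $\varphi'(t)\geq1$.}
\end{equation}
By the convexity of~$\varphi$, Lemma~\ref{Lem.Riccati} gives
$T:=M'-\frac34M^2>0$ on $[t,A]$. The difference $f:=\vartheta-M$ solves
$$
  f'=\Big[\frac\varphi y+\frac34(\vartheta+M)\Big]f-T \,,\qquad f(A)=0 \,.
$$
At~$A$, the quotient $\varphi f/y$ tends to $-\frac12f'(A)$.
Hence $f'(A)=-\frac23T(A)<0$, and $f>0$ just to the left of~$A$.
At a largest zero of~$f$ in $[t,A)$ we would have $f'=-T<0$,
which is impossible. This proves~\eqref{theta.M}.

Next we claim that $0<\alpha<2\varphi$ on $(0,A)$. This is true near
zero, since $\alpha'(0)=2-2\Phi(0)/y(0)=2+4N(0)>0$.
Suppose that it first fails at some $t_0<A$.
Then $\kappa>0$ on $(0,t_0)$ by~\eqref{system}, and so $\sigma(t_0)>0$.

Assume that $\alpha(t_0)=0$. From $N\leq\frac12$, the monotonicity
of~$R$ and $\int_t^A\sqrt y\,R=\frac13y^{3/2}$, we get
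$\sigma\leq1/R$. At~$t_0$ this gives
$R^2=\frac12R\sigma y\leq\frac12y$, whence
$\Phi=R^2-2yN\leq\frac9{10}y$. By~\eqref{system},
$\alpha'(t_0)=2-2\Phi/y>0$, a contradiction.

Assume instead that $\alpha(t_0)=2\varphi(t_0)$, so that
$\vartheta(t_0)=\sigma(t_0)>0$. To the right of~$t_0$, the
function~$\vartheta$ stays positive as long as $M<0$, because at a zero
we would have $y\vartheta'=-\varphi M>0$.
Combined with~\eqref{theta.M}, this shows that $\vartheta>M$ on
$[t_0,A)$. By~\eqref{theta}, $\sqrt y\,(2\varphi-\alpha)$ is then
strictly decreasing on $[t_0,A]$, although it vanishes at both ends.

The claim is proved. It implies that $\kappa>0$ on $(0,A)$,
and hence that $\sigma$ is strictly increasing on $[0,A]$.
\end{proof}

\section{Rolls minimise the energy}\label{Sec.proofs}

By~\eqref{system}, the function $\alpha+\frac13\sigma p^2$
satisfies~\eqref{HJ} for $|t|\leq A$, with $H=\kappa\,(p^2-y)^2$.
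It cannot be continued in this form to all~$t$, since~\eqref{HJ} would
require $\sigma'\geq\frac34\sigma^2$ and $\sigma$ would blow up.
We therefore replace the parabola by a tangent line for large~$p$.

\subsection{Continuation beyond the amplitude}
Let $K:=1.4\,\eps\,\sigma(A)^2$.

\begin{Lemma}\label{Lem.extension}
The function $\sigma$ has a positive, continuous and piecewise smooth
extension to $[A,\infty)$ such that, for $t>A$ and for both one-sided
derivatives,
\begin{equation}\label{extension}
  \frac K\sigma\leq4\varphi \,,\qquad
  g:=\varphi\,(M-\sigma)
  >K\Big[\frac14+\frac13\Big(\frac1\sigma\Big)'\Big]\geq0 \,.
\end{equation}
\end{Lemma}
\begin{proof}
Put $A_1:=\sqrt{1.35\,\eps}$ and $A_2:=\sqrt{5\eps/3}$, so that
$A\leq A_1<A_2$. We define
$$
  \frac1{\sigma(t)}:=\frac1{M(A)}-\frac34(t-A)\ \ \text{on }[A,A_2] \,,
  \qquad
  \sigma(t):=\min\Big\{\sigma(A_2),\frac{2t}{t^2+m}\Big\}
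  \ \ \text{on }[A_2,\infty) \,.
$$

Since $\varphi'(A)>1$, Lemma~\ref{Lem.Riccati} shows that on $[A,A_2]$
the function~$M$ is positive and increasing, and that $1/M+\frac34t$
is strictly decreasing. Hence $0<\sigma<M$ on $(A,A_2]$.
The square bracket in~\eqref{extension} vanishes on this piece,
so the condition on~$g$ holds there.

At $A_1$ we have $\gamma\geq-0.0781$, and~\eqref{scaled} gives
$\varphi'\leq1+0.4062\,\eps$ and $\varphi\geq1.115\sqrt\eps$.
Therefore $M(A)\leq M(A_1)\leq0.729\sqrt\eps$, and
$$
  K\leq0.75\,\eps^2 \,,\qquad
  \frac1{\sigma(A_2)}\geq\frac1{M(A_1)}-\frac34(A_2-A_1)
  \geq\frac{1.27}{\sqrt\eps} \,.
$$
In particular, $\sigma(A_2)<1.5\sqrt\eps<2A_2/(A_2^2+m)$.
Thus $\sigma$ is continuous at~$A_2$ and constant on $[A_2,A_3]$,
where $A_3>2$ is the larger root of $t^2+m=2t/\sigma(A_2)$.

At $A_2$ we have $0<\gamma\leq0.035$, so that
$\varphi'\geq1+0.637\,\eps$ and $\varphi\leq1.314\sqrt\eps$. Hence
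$$
  g(A_2)\geq\Big(1.274-\frac{1.314}{1.27}\Big)\eps>0.23\,\eps>\frac K4 \,.
$$
On $[A_2,A_3]$, \eqref{convex} gives
$g'=2\varphi''-\sigma\varphi'\geq0$, so $g>K/4$ throughout.

For $t\geq A_3$ we have $0\leq(1/\sigma)'\leq\frac12$ and
$\Phi\leq0.521(t^2+m)^2$, whence $\varphi'\geq1.38\,t$. Therefore
$$
  g=2\varphi'-2-\frac{2t^2}{\varphi'}\geq1.31\,t-2>0.6>\frac{5K}{12} \,.
$$

Finally, on $[A,A_3]$ we have
$K/\sigma\leq1.4\,\eps\,\sigma(A)\leq1.03\,\eps<4\sqrt\ell\leq4\varphi$,
while $K/\sigma<t<\varphi$ for $t\geq A_3$.
\end{proof}

\subsection{The calibration}
Extend $\alpha$ by $\alpha:=2\varphi$ for $t\geq A$. Let
$p_1:=\sqrt{1.4\,\eps}$ for $0\leq t\leq A$ and $p_1:=\sqrt K/\sigma$
for $t\geq A$. Both $\alpha$ and~$p_1$ are continuous at~$A$.
For $t\geq0$ we set
$$
  \Theta(t,p):=\alpha+\tfrac13\sigma\chi \,,\qquad
  \chi:=2p\hat p-\hat p^2 \,,\qquad \hat p:=\min\{p,p_1\} \,,
$$
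and we extend $\Theta$ as an odd function of~$t$.
Since $\chi$ is convex in~$p$ and $0\leq p\chi_p=2p\hat p\leq2\chi$,
Lemma~\ref{Lem.signs} shows that $\Theta$ is admissible. Furthermore,
$$
  \Psi=\alpha+\sigma\psi \,,\qquad
  \psi:=\tfrac13(4p\hat p-\hat p^2) \,,\qquad
  0\leq\psi\leq\chi\leq p^2 \,.
$$

\begin{Proposition}\label{Prop.HJ}
With this $\Theta$ and with $\Phi$ given by~\eqref{Phi}, we have
$H\geq0$. For $0<|t|<A$, equality holds only if $p^2=y(t)$.
Moreover, $H\geq\omega(t)p^2$ for a continuous function $\omega\geq0$
that is positive for $|t|>A$.
\end{Proposition}
\begin{proof}
As $H$ is even in~$t$, we may take $t>0$.
For $t<A$, \eqref{system} gives
$$
  H=\kappa\,(y^2-2yp^2+p^2\chi)+\tfrac12\alpha\sigma\,(p^2-\psi)
  +\tfrac14\sigma^2(p^2\chi-\psi^2) \,.
$$
The last two terms are non-negative. If $p\leq p_1$, the first bracket
equals $(p^2-y)^2$. If $z:=p/p_1>1$, then, because $y<p_1^2$,
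it exceeds
$$
  p_1^4\,\big[1-2z^2+z^2(2z-1)\big]=p_1^4\,(z-1)^2(2z+1)>0 \,.
$$

For $t>A$ the product $\sigma p_1$ is constant, so that
$\Theta_t=2\varphi'+\frac13\sigma'\hat p^2$. Consequently,
$$
  H=p^2\Big\{g-\sigma^2\hat p^2
  \Big[\frac14+\frac13\Big(\frac1\sigma\Big)'\Big]\Big\}
  +\varphi\sigma\,(p^2-\psi)-\tfrac14\sigma^2(\psi^2-p^2\hat p^2) \,.
$$
The last two terms vanish for $p\leq p_1$. For $z=p/p_1>1$,
$$
  \psi^2-p^2p_1^2=\tfrac19p_1^4(z-1)(7z-1)
  \leq\tfrac13p_1^4(z-1)(3z-1)=p_1^2\,(p^2-\psi) \,,
$$
and their sum is non-negative since
$\sigma p_1^2=K/\sigma\leq4\varphi$.
Finally, $\sigma^2\hat p^2\leq K$. By~\eqref{extension}, the expression
in braces therefore has a positive lower bound when $t$ ranges over a
compact subset of $(A,\infty)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{Thm.torus} and~\ref{Thm.curved}}
Theorem~\ref{Thm.curved} follows from Theorem~\ref{Thm.principle} and
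Proposition~\ref{Prop.HJ}. On a flat torus, mollification and Fatou's
lemma give
\begin{equation}\label{Fatou}
  \E_\eps^\Omega[u]-e_\eps|\Omega|
  \geq\int_\Omega\omega(u)\,|\nabla u|^2\geq0
\end{equation}
for all $u\in W^{2,2}(\Omega)\cap L^4(\Omega)$.
This proves~\eqref{main}. The rolls $U(n\cdot x+x_0)$ give equality
whenever they are defined on~$\Omega$.

Conversely, suppose that equality holds. Since $\Phi>0$, the
function~$u$ is not constant. By~\eqref{Fatou}, $(|u|-A)_+$ is
constant, and hence $|u|\leq A$. Being a bounded minimiser, $u$~solves
$(1+\Delta)^2u=\eps u-u^3$ and is smooth by elliptic regularity.
It is then real-analytic, as is every smooth solution of an analytic
elliptic equation~\cite{Mo}.

All three terms on the right of~\eqref{identity} must vanish.
The first two show that $\Omega'$ has full measure and that
$|\nabla u|^2=y(u)$. Differentiating this relation gives $\mu=0$.
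For small~$\delta$, the function $\Theta^\delta$ of~\eqref{mollify}
agrees with~$\Theta$ for $|t|\leq A$ and $p^2\leq y(t)$, because
$\max y<1.4\,\eps$. Moreover, $y'=-\alpha-\sigma y$, so the graph
of~$y$ is one of the curves used in~\eqref{C}. On this graph the
weight associated with~$\Theta^\delta$ is therefore
$$
  c\big(t,y(t)\big)=\frac{2}{3\,y(t)}\int_{|t|}^A\sigma y>0 \,,
  \qquad |t|<A \,,
$$
independently of~$\delta$. Letting $\delta\to0$ in~\eqref{remainder}
and using $\mathcal{R}[u]=0$, we obtain $P=0$ on~$\Omega'$.

As $\mu=0$ and $P=0$, the field $n=\nabla u/|\nabla u|$ is locally
constant on~$\Omega'$. Together with $|\nabla u|^2=y(u)$, this gives
$u=U(n\cdot x+x_0)$ on a ball. By analyticity, the same holds on all
of~$\Real^d$.
\hfill\qed

\subsection{Comments on Theorem~\ref{Thm.torus}}
\subsubsection{The symmetry $u\mapsto-u$ is essential}
The weight~$C$ has to vanish at both ends of every curve in
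Lemma~\ref{Lem.weight}, and it is the oddness of~$\Theta$ that ensures
this. If a cubic term is added to~\eqref{energy}, hexagons are
preferred to rolls close to onset~\cite{CH}.

\subsubsection{Neumann boxes}
By even reflection, Theorem~\ref{Thm.torus} applies to rectangular
boxes with the condition $\partial u/\partial\nu=0$. If one side is an
integer multiple of~$\pi/k$, then every global minimiser is a roll,
whatever the lengths of the other sides.

\subsubsection{Some upper bound on $\eps$ is necessary}
For large~$\eps$ the minimisers are the constants $\pm\sqrt{\eps-1}$,
as follows by scaling from the interpolation inequality
of~\cite{CDFL}. Theorem~\ref{Thm.principle} itself involves no
restriction on~$\eps$, but we have constructed an admissible
calibration only for $\eps\leq1$. We expect that no further pattern
intervenes.

\begin{Conjecture}
For every $\eps>1$ and in every dimension, the least energy per unit
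volume is attained either by a roll or by a constant.
\end{Conjecture}

\end{document}
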